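\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Translating solitons for powers of Gauss curvature]{Classification of translating solitons \\ to flows by super-affine-critical powers \\ of Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

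\begin{abstract}
We study translating solitons to the flow by the power $\alpha$ of the Gauss curvature in $\R^{n+1}$, for $\frac1{n+2}<\alpha<\frac12$ and $1/\alpha\notin\mathbb Z$. This is the range between the theorem of J\"orgens, Calabi and Pogorelov and the theorem of Urbas. In every dimension, we show that the solitons lying above a paraboloid correspond bijectively to pairs $(\Omega,Q)$. Here $\Omega$ is a bounded convex domain of dimension less than $n+2-\frac1\alpha$, the cross-section of the asymptotic cylinder, and $Q$ is a nonnegative quadratic form of rank less than $\frac1\alpha-2$ in the directions orthogonal to $\Omega$. For $\alpha>\frac27$ we show that every soliton lies above a paraboloid, so that the list is complete.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $\alpha>0$. A family of complete convex hypersurfaces $\Sigma_t=F(M^n,t)\subset\R^{n+1}$ moves by the {\em $\alpha$-Gauss curvature flow} ($\alpha$-GCF) if
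\[
\tfrac{\p}{\p t}F=-K^\alpha\nu ,
\]
where $K$ is the Gauss curvature and $\nu$ is the outer unit normal.

\smallskip

The case $\alpha=1$ goes back to W. Firey \cite{Fi}. Closed solutions converge after rescaling to ellipsoids when $\alpha$ is the affine-critical power $\frac1{n+2}$, by B. Andrews \cite{An96}. They converge to spheres for every larger power, by work culminating in \cite{An99,GN,AGN,BCD}.

\smallskip

The basic non-compact ancient solutions are the {\em translating solitons}, or {\em translators}, $\Sigma_t=\Sigma+te_{n+1}$. By a translator we mean a hypersurface $\Sigma=\p\{x\in\cD,\ x_{n+1}>u(x)\}$, where $u$ is a convex function on an open convex set $\cD\subset\R^n$ such that
\begin{equation}\label{eq-u}
\det D^2u=(1+|Du|^2)^{\frac q2},\qquad q:=n+2-\frac1\alpha,
\end{equation}
in the sense of Alexandrov, and all supporting planes of $\Sigma$ at points over $\p\cD$ are vertical. We call $\cD\times\R$ the {\em asymptotic cylinder} of $\Sigma$. The Legendre transform $v=u^*$ identifies translators with the convex solutions of
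\begin{equation}\label{eq-v}
\det D^2v=(1+|\xi|^2)^{-\frac q2}\qquad\text{in }\R^n;
\end{equation}
see Proposition \ref{prop-legendre}. Translating $\Sigma$ adds an affine function to $v$.

\smallskip

Translators are the pieces from which collapsed ancient solutions are assembled. For $\alpha=1$, B. Choi, K. Choi and P. Daskalopoulos \cite{CCD} proved that an ancient solution asymptotic to a cylinder with bounded $C^{1,1}$ cross-section is either a translator or the unique oval made of two translators. An ancient solution in a slab was found in \cite{CCN}. Very recently X.-J. Wang and R. Zhu \cite{WZ} classified all compact ancient solutions for $\alpha=1$.

\smallskip

This theory relies on the theorem of J. Urbas \cite{Ur1,Ur2}: for $\alpha>\frac12$, translators correspond bijectively to bounded convex domains $\cD$. At $\alpha=\frac1{n+2}$ they are paraboloids, by the theorem of J\"orgens, Calabi and Pogorelov, and so they are described by quadratic forms. Below the affine-critical power, B. Choi, K. Choi and S. Kim \cite{CCK} classified the translating surfaces in $\R^3$. In the range $\frac1{n+2}<\alpha\le\frac12$, Urbas constructed a rotationally symmetric entire translator, and H. Jian and X.-J. Wang \cite{JW} showed that there are infinitely many other translators.

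\smallskip

In this paper we classify translators in this intermediate range, in all dimensions, under a growth condition which is automatic for $\alpha>\frac27$. The answer combines the two classical ones. A translator behaves like a solution of Urbas in some directions and like a paraboloid in others, and it is rotationally symmetric in the remaining ones. {\em Throughout the paper we assume}
\[
\tfrac1{n+2}<\alpha<\tfrac12,\quad \tfrac1\alpha\notin\mathbb Z,\qquad\text{that is,}\qquad 0<q<n,\quad q\notin\mathbb Z .
\]

\begin{definition}[Admissible pairs and models]\label{def-model}
An {\em admissible pair} $(\Omega,Q)$ consists of a bounded open convex subset $\Omega$ of a subspace of dimension $l<n+2-\frac1\alpha$, and a nonnegative quadratic form $Q$ on $\R^n$ of rank $k<\frac1\alpha-2$ which vanishes on that subspace. If $l=0$, then $\Omega=\{0\}$ and $|\Omega|=1$.

We use orthogonal coordinates $\xi=(\eta,y,z)\in\R^l\times\R^j\times\R^k$ in which $\Omega\subset\R^l$ and $Q=Q(z)$, and we put
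\[
s:=q-l\in(0,j),\qquad \sigma:=2-\frac sj\in(1,2),\qquad c_l:=\int_{\R^l}(1+|\eta|^2)^{-\frac q2}d\eta .
\]
The {\em model} of the pair is
\[
V(\xi)=h_\Omega(\eta)+W(y,z),\qquad W(y,z)=\gamma|y|^\sigma+Q(z).
\]
Here $h_\Omega$ is the support function, and $\gamma>0$ is determined by $|\Omega|\det D^2W=c_l|y|^{-s}$.
\end{definition}

Our first result shows that every model is attained.

\begin{theorem}[Existence of translators]\label{thm-exist}
For every admissible pair $(\Omega,Q)$ there is a translator whose Legendre transform satisfies
\begin{equation}\label{eq-asymp}
|v-V|\le C\,(1+|\eta|+|y|^\sigma+|z|^2)^{1-\delta}
\end{equation}
for some $C,\delta>0$. Its domain is $\cD=\Omega\times\R^{n-l}$, and $Q(\xi)=\lim_{\lambda\to\infty}\lambda^{-2}v(\lambda\xi)$.
\end{theorem}

We say that $\Sigma$ {\em lies above a paraboloid} if $u\ge c|x|^2-C$ on $\cD$ for some $c,C>0$. Equivalently, $v\le C(1+|\xi|^2)$. The translators in Theorem \ref{thm-exist} have this property, and our main result is the converse.

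\begin{theorem}[Uniqueness of translators]\label{thm-unique}
Every translator which lies above a paraboloid satisfies \eqref{eq-asymp} for exactly one admissible pair. Two translators with the same pair differ by a translation along $\{0\}\times\R^{n-l}\times\R$.
\end{theorem}

\begin{theorem}[Classification without growth assumption]\label{thm-auto}
If $\alpha>\frac27$, then every translator lies above a paraboloid. Hence Theorem \ref{thm-exist} lists all translators.
\end{theorem}

\begin{remark}
By uniqueness, each of these translators is $O(j)$-invariant after a translation. For $\frac27<\alpha<\frac13$, for instance, a translator is determined by a convex domain of dimension at most $n-2$ and a form of rank at most one. Non-entire translators exist as soon as $\alpha>\frac1{n+1}$, and they form an infinite-dimensional family as soon as $\alpha>\frac1n$.
\end{remark}

\begin{remark}
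Two questions are left open. We do not know whether the growth assumption can be dropped for $\alpha\le\frac27$; it is used only in Lemma \ref{lem-good}. We also do not treat integer values of $1/\alpha$, for which the volume formula \eqref{eq-vol} acquires a logarithm.
\end{remark}

\smallskip

The paper is arranged as follows. Section \ref{sec-prelim} contains estimates for sections and a maximum principle for sequences of solutions. The measure in \eqref{eq-v} is not doubling when $q>1$, and its blow-downs may be singular. Lemma \ref{lem-prop} therefore takes the place of the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}.

In Section \ref{sec-conv} we show that some blow-down of $v$ is a model. The quadratic part is split off by second differences, in the spirit of Caffarelli and Li \cite{CL}; see \cite{JX,JS,LLMZ} for related splitting theorems. To show that the limiting domain is a cylinder we adapt a reflection argument of Wang and Zhu \cite{WZ}. The remaining part is identified by the monotonicity formula of Collins and Tong \cite{CT} and by the classification of shrinkers. The relation between translators and shrinkers of one dimension less was observed in \cite{CCK}.

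In Section \ref{sec-stab} we prove that closeness to a model passes from large scales to small ones, with a power rate. The compactness method there follows Savin \cite{Sa}. Theorem \ref{thm-exist} is deduced in Section \ref{sec-exist}, and Theorems \ref{thm-unique} and \ref{thm-auto} in Section \ref{sec-unique}.

\section{Preliminaries}\label{sec-prelim}

We write $\mu_v(F)=|\p v(F)|$ for the Monge--Amp\`ere measure. We use its weak continuity, the comparison principle, and the solvability and stability of the Dirichlet problem; see \cite{Fig}. We also use two theorems of Caffarelli \cite{Ca90,Fig}. Where $\mu_v$ has a smooth positive density, a contact set of $v$ with a supporting plane has no extreme point unless it is a single point. There, a strictly convex solution is smooth, with interior estimates.

For smooth strictly convex $v$ we put $L_v=v^{ab}\p_{ab}$, where $(v^{ab})=(D^2v)^{-1}$. By the concavity of $\log\det$,
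\begin{equation}\label{eq-conc}
\det D^2\tilde v=\det D^2v\quad\Longrightarrow\quad L_v(\tilde v-v)\ge0 .
\end{equation}
Cofactor matrices of Hessians are divergence free. Hence, for $\chi\in C_c^2$,
\begin{equation}\label{eq-cof}
\int\chi\,d(\mu_v-\mu_{\tilde v})=\int(v-\tilde v)\,\mathcal U^{ab}\chi_{ab},\qquad \mathcal U=\int_0^1\cof D^2\big(\theta v+(1-\theta)\tilde v\big)\,d\theta .
\end{equation}
Since $\cof D^2v\,(e,e)=\mu_{v+(e\cdot\xi)^2/2}-\mu_v$, the cofactor matrix of any convex function is a nonnegative matrix measure, weakly continuous under locally uniform convergence. So \eqref{eq-cof} holds for all convex functions.

For a convex function $v$ we set
\[
v^\circ(\xi)=v(\xi)+v(-\xi)-2v(0),\qquad E_t=\{v^\circ<t\}.
\]
The next lemma is a version of Caffarelli's estimates for centered sections \cite{Ca96}. It needs the doubling property at one point only.

\begin{lemma}\label{lem-sec}
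Let $v$ be lower semicontinuous and convex, with $0\in\Int\dom v$ and with no line in its graph. Suppose that $\mu_v(S)\le C_*\mu_v(\frac12S)$ for all bounded convex sets with $0\in S\subset\dom v$. For each $t>0$ there is an affine function $\ell_t$ with $\ell_t(0)=v(0)+t$ such that $S_t=\{v<\ell_t\}$ is bounded and has barycenter $0$. With constants depending only on $n$ and $C_*$:
\begin{enumerate}[{\em (i)}]
\item $\frac1nS_t\subset E_{2t}\subset nS_t$, and $|S_t|\,\mu_v(S_t)\approx t^n$;
\item $\ell_t-v\le Ct\theta^{1/n}$ in $S_t\setminus(1-\theta)S_t$, for $0<\theta\le1$;
\item $v$ is finite on $\R^n$, and $v^\circ(2\xi)\le Cv^\circ(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $p\mapsto\int(v(0)+t+p\cdot\xi-v)_+d\xi$ is lower semicontinuous and coercive, and it is finite exactly on $\Int\dom v^*$. Its minimizer gives $\ell_t$.

Since the barycenter is $0$, we have $-S_t\subset nS_t$. This gives the inclusions in (i), and $\ell_t-v\le(n+1)t$. Put $g=v-\ell_t$, and denote polar sets by a star. Then
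\[
\p g(\tfrac12S_t)\subset Ct\,S_t^*,\qquad \p g(S_t)\supset|g(\xi)|\Int(S_t-\xi)^*\quad\text{for }\xi\in S_t .
\]
If $\xi\notin(1-\theta)S_t$, then $|(S_t-\xi)^*|\ge c/(\theta|S_t|)$. With the doubling property, this proves (i) and (ii).

For (iii), fix a line through $0$ and let $(-a_t,b_t)$ be its intersection with $S_t$. If $t'\ge2t$, then $\ell_{t'}-\ell_t\ge t'/2$ on one of the two half-lines. By (ii), either $b_t\le(1-c)b_{t'}$ or $a_t\le(1-c)a_{t'}$. So the points $(\log a_{2^it},\log b_{2^it})$, $i\ge0$, are uniformly separated in the plane. By (i), $a_t$ and $b_t$ are comparable to the radius of $E_{2t}$ along the line, and this radius is nondecreasing in $t$. It must therefore double after a bounded number of steps. Thus $2E_t\subset E_{Ct}$.
\end{proof}

\begin{prop}\label{prop-legendre}
The Legendre transform is a bijection from translators to entire convex solutions of \eqref{eq-v}. These solutions are smooth and strictly convex.
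\end{prop}

\begin{proof}
Let $f=(1+|\xi|^2)^{-q/2}$. Equation \eqref{eq-u} means that $\int_{\p u(F)}f=|F|$. The function $u$ is differentiable almost everywhere and has no subgradients over $\p\cD$. Hence $v=u^*$ satisfies $\mu_v=f\,d\xi$ on $\dom v$. For fixed $\xi_*\in\Int\dom v$ we have $f(\xi_*+2\xi)\le Cf(\xi_*+\xi)$. So Lemma \ref{lem-sec} applies with origin $\xi_*$, and $v$ is entire. Its contact sets contain no lines, so they have extreme points. Thus $v$ is strictly convex and smooth. The converse is immediate.
\end{proof}

Suppose that $v$ is as in Lemma \ref{lem-sec} and that $\mu_v$ is invariant under translations along a subspace $Z$. Mollify $\mu_v$, add a small constant, and solve the Dirichlet problem in $S_t$ with boundary values $\ell_t$. This gives smooth strictly convex functions which converge uniformly to $v$ in $S_t$ and have $Z$-invariant densities. We call them {\em invariant approximations}. We write $\delta_e^2v(\xi)=v(\xi+e)+v(\xi-e)-2v(\xi)$, and $|\cdot|_t$ for the norm with unit ball $E_t$.

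\begin{lemma}\label{lem-pog}
In this situation, $\delta^2_ev(\xi)\le Ct|e|_t^2$ whenever $e\in Z$ and $\xi\pm e\in cE_t$. In particular,
\[
E_{Mt}\cap Z\subset C\sqrt M\,E_t\qquad\text{for }M\ge1 .
\]
The constants depend only on $n$ and $C_*$.
\end{lemma}

\begin{proof}
Pogorelov's estimate states the following: if $g$ is smooth and strictly convex, vanishes on the boundary of a bounded domain, and $\p_e\det D^2g=0$, then $|g|\,g_{ee}\le C(n)\sup g_e^2$. We apply it to the invariant approximations of $g=v-\ell_t+t/2$. By Lemma \ref{lem-sec} (ii), $\{g<0\}\subset(1-c)S_t$, so $|g_e|\le Ct|e|_t$ there. Also $g\le-t/4$ on $\frac14S_t$. This gives the first assertion. For the second, use the first at height $Mt$ with $\xi=0$ and $e\in\p E_t$. It gives $|e|_{Mt}\ge cM^{-1/2}$.
\end{proof}

The following strong maximum principle rests on the sharp constant in the Alexandrov--Bakelman--Pucci argument.

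\begin{lemma}\label{lem-prop}
Let $v_i$ be smooth strictly convex functions, on domains exhausting $\R^n$, which converge locally uniformly to $\bar v$. Assume that the support of $\mu_{\bar v}$ is a subspace $H$, and that $\mu_{\bar v}$ is absolutely continuous with respect to Lebesgue measure on $H$. Let $\psi_i\ge0$ be smooth, with $L_{v_i}\psi_i\le0$ and $\psi_i(\xi_i)\to0$ for a bounded sequence $\xi_i$. Then
\[
\mu_{v_i}(\{\psi_i>\e\}\cap B_R)\to0\qquad\text{for all }\e,R>0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. So we may assume that $\psi_i$ $\Gamma$-converges to a lower semicontinuous function $\psi$. The set $N=\{\psi=0\}$ is closed and non-empty. For compact $P\subset\Int\dom\bar v^*$, let $\Gamma(P)$ be the set of points which minimize $\bar v-p\cdot\xi$ over $N$ for some $p\in P$.

For $a>0$, let $\Gamma_i^a$ be the set of minimizers of $\psi_i+a(v_i-p\cdot\xi)$, $p\in P$, over a large ball. The functions $\bar v-p\cdot\xi$ are uniformly coercive. So we can choose the ball, depending only on $P$, in such a way that the minimizers are interior for large $i$. At a minimizer,
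\[
p=Dv_i+a^{-1}D\psi_i,\qquad D^2v_i+a^{-1}D^2\psi_i\ge0,\qquad \psi_i\le Ca+o(1).
\]
By the arithmetic-geometric mean inequality, the determinant of this matrix is at most $\det D^2v_i$. The area formula gives
\begin{equation}\label{eq-abp}
\mu_{v_i}(\Gamma_i^a)\ge|P| .
\end{equation}
As $i\to\infty$ and then $a\to0$, the sets $\Gamma_i^a$ accumulate only on $\Gamma(P)$. Hence $\mu_{\bar v}(\Gamma(P))\ge|P|$.

We claim that $H\subset N$. Otherwise, choose $P\subset\p\bar v(H\setminus N)$ of positive measure, consisting of points where $\bar v^*$ is differentiable. For $p\in P$, the unique minimum point of $\bar v-p\cdot\xi$ lies in $H\setminus N$. So each point of $\Gamma(P)\cap H$ lies on the boundary of a non-empty open convex subset of $H$ which is disjoint from $N$. It is therefore not a density point of $N\cap H$. This gives $\mu_{\bar v}(\Gamma(P))=0$, a contradiction.

Now choose $P\subset\p\bar v(\bar B_R\cap H)$, consisting of points of differentiability, with $|P|\ge\mu_{\bar v}(\bar B_R)-\delta$. By the claim, $\Gamma(P)\subset\bar B_R$. So $\Gamma_i^a\subset B_{R+\delta}\cap\{\psi_i\le\e\}$ for small $a$ and large $i$. By \eqref{eq-abp}, the upper limit of the measures in the statement is at most $\mu_{\bar v}(\bar B_{R+\delta})-|P|$. This tends to $0$ with $\delta$.
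\end{proof}

We finish by describing the rescalings. Fix $(l,j,k)$ with $l<q<l+j$ and $l+j+k=n$. We write $\zeta=(y,z)$, and $x=(x',x'')$ for the variables dual to $(\eta,\zeta)$. We put
\[
H=\{\eta=0\},\qquad Z=\{\eta=0,\ y=0\},\qquad\Theta_t\xi=(t\eta,\,t^{1/\sigma}y,\,t^{1/2}z).
\]
Every model satisfies $V\circ\Theta_t=tV$.

\begin{definition}
An invertible linear map $A$ is {\em adapted} if
\[
|A\xi|^2=a^2\big(|\Lambda\eta|^2+|y|^2+|\Delta z|^2\big)
\]
for some $a>0$ and positive definite matrices $\Lambda,\Delta$. We set
\[
\e(A)=a^{-1}+\|\Lambda^{-1}\|+\|\Delta\|,\qquad t(A)^n=\frac{(\det A)^2}{a^q\det\Lambda},\qquad v_A=\frac{v\circ A}{t(A)} .
\]
Terms belonging to a factor of dimension zero are omitted.
\end{definition}

If $v$ solves \eqref{eq-v}, then $v_A$ solves
\begin{equation}\label{eq-A}
\det D^2v_A=f_A:=\det\Lambda\,\big(a^{-2}+|\Lambda\eta|^2+|y|^2+|\Delta z|^2\big)^{-\frac q2}.
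\end{equation}
The integral of $f_A$ in $\eta$ is $g_A=c_l(a^{-2}+|y|^2+|\Delta z|^2)^{-s/2}$. Since $0<s<j$, there is $c>0$ such that, for $\rho\ge1$ and $\e(A)\le1$,
\begin{equation}\label{eq-dens}
\int_{\{|\zeta|\le\rho\}}|\eta|^cf_A\,d\xi+\int_{\{|\zeta|\le\rho\}}\big|g_A-c_l|y|^{-s}\big|\,d\zeta\le C\rho^C\e(A)^c .
\end{equation}
Finally, $t(\Theta_r)=r$ and $t(A\Theta_r)=r\,t(A)$. With $\beta=\min\{1-\frac1\sigma,\frac1\sigma-\frac12\}$,
\begin{equation}\label{eq-eps}
r^{-\beta}\e(A)\le\e(A\Theta_r)\le r^{-1}\e(A)\qquad\text{for }r\le1 .
\end{equation}

\section{Convergence of solution at infinity}\label{sec-conv}

Throughout this section $v$ solves \eqref{eq-v}, and $v\ge v(0)=0$. The goal is Proposition \ref{prop-conv}: along some sequence of scales $v$ converges to a model, and the axes of $E_t$ separate into the corresponding three groups at all large scales.

Let $a_i(t)$ be the least circumradius of the intersection of $E_t$ with a subspace of dimension $n-i+1$. The numbers $a_1\ge\dots\ge a_n$ tend to infinity with $t$, and they are comparable to the semi-axes of the John ellipsoid of $E_t$. The functions $X_i(\tau)=\log a_i(e^\tau)$ are nondecreasing and $1$-Lipschitz. Let $m$ be the integer with $m-1<q<m$. Integrating \eqref{eq-v} over a box gives
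\begin{equation}\label{eq-mass}
\mu_v(S_t)\approx a_m^{m-q}\,a_{m+1}\cdots a_n .
\end{equation}
So Lemma \ref{lem-sec} (i) becomes
\begin{equation}\label{eq-vol}
\sum_{i<m}X_i+(1+m-q)X_m+2\sum_{i>m}X_i=n\tau+O(1).
\end{equation}

Let $t_\nu=e^{\tau_\nu}\to\infty$. Along a subsequence, $a_i(t_\nu)/a_m(t_\nu)$ tends to $\infty$ for $i\le l$, to a positive number for $l<i\le l+j$, and to $0$ for the last $k$ indices. Here $l<q<l+j$, and we call $(l,j,k)$ the {\em type} of the sequence. Let $A_\nu$ send the coordinate vectors to the axes of the John ellipsoid, with the lengths of the middle $j$ axes replaced by $a_m$. Then $A_\nu$ is adapted, $\e(A_\nu)\to0$, and $t(A_\nu)\approx t_\nu$ by \eqref{eq-vol}.

By Lemma \ref{lem-sec} (iii), a subsequence of $v_{A_\nu}$ converges locally uniformly to a function $\hat v\ge0$. We call it a {\em blow-down}, and we denote its sections by $\hat E_M$ and $\hat S_M$. By \eqref{eq-dens},
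\begin{equation}\label{eq-limit}
\mu_{\hat v}=c_l\,\delta_0(d\eta)\otimes|y|^{-s}d\zeta .
\end{equation}
Lemmas \ref{lem-sec} and \ref{lem-pog} apply to $\hat v$ with $C_*=2^n$. Using the span of the last $n-i+1$ axes in the definition of $a_i$, we get
\begin{equation}\label{eq-P}
\limsup_{\nu\to\infty}\big(X_i(\tau_\nu+T)-X_i(\tau_\nu)\big)\le\tfrac T2+C(n)\qquad\text{for }i>l+j,\ T\ge0 .
\end{equation}
Note also that $|A_\nu\xi|/a_m(t_\nu)$ tends to $|y|$ on $H$ and to infinity off $H$. So the ratios between the middle $j$ axes at height $Mt(A_\nu)$ are, in the limit, comparable to those of the projection of $\hat E_M\cap H$ to the $y$-space.

\begin{lemma}\label{lem-k}
There is $k\le n-m$ such that, as $t\to\infty$, $a_{n-k}\approx a_m$ and $a_i/a_m\to0$ for $i>n-k$.
\end{lemma}

\begin{proof}
Let $\tau_\nu,T_\nu\to\infty$. Along a subsequence, the limits
\[
x_i(\theta)=\lim\frac{X_i(\tau_\nu+\theta T_\nu)-X_i(\tau_\nu)}{T_\nu},\qquad d_i(\theta)=\lim\frac{(X_m-X_i)(\tau_\nu+\theta T_\nu)}{T_\nu}
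\]
exist on $[0,1]$, where $d_i$ may be infinite. Let $i>m$. Almost everywhere, $x_i'=x_m'$ on $\{d_i=0\}$. On $\{d_i>0\}$ we have $x_i'\le\frac12$, because \eqref{eq-P} applies there with any fixed $T$. So \eqref{eq-vol} gives
\[
n\le m-1+(1+m-q)x_m'+2(n-m)\max\{x_m',\tfrac12\}.
\]
For $x_m'=\frac12$ the right side is less than $n$. Hence $x_m'\ge\frac12+3c$ for some $c(n,q)>0$.

It follows that, for a large fixed $T$ and all large $\tau$,
\[
X_m(\tau+T)-X_m(\tau)\ge(\tfrac12+2c)T .
\]
If $(X_m-X_i)(\tau)$ is also large, then $X_i(\tau+T)-X_i(\tau)\le(\frac12+c)T$ by \eqref{eq-P}. So each $X_m-X_i$, $i>m$, is either bounded or tends to infinity.
\end{proof}

All sequences thus have the same $k$. We put $Y(\tau)=\sum_{i>n-k}(X_i(\tau)-\tau/2)$. By \eqref{eq-P} there is $C_0>0$ such that, for every $\e>0$ and all sufficiently large $\tau$,
\begin{equation}\label{eq-Y}
Y(\tau+T)\le Y(\tau)+C_0+\e T\qquad\text{for all }T\ge0 .
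\end{equation}

\begin{definition}
A sequence $\tau_\nu\to\infty$ is {\em good} if there are $C_1$ and $\delta_\nu\to0$ such that $Y(\tau_\nu+T)\ge Y(\tau_\nu)-C_1-\delta_\nu T$ for all $T\ge0$.
\end{definition}

\begin{lemma}\label{lem-good}
If $v\le C(1+|\xi|^2)$, or if $\alpha>\frac27$, then a good sequence exists.
\end{lemma}

\begin{proof}
In the first case $Y$ is bounded below, and we let $\tau_\nu$ minimize $Y(\tau)+\tau/\nu$ on $[\nu,\infty)$.

In the second case $n-q<\frac32$. If $k=0$ there is nothing to prove. So let $k=1$. Then $m=n-1$ and $m-q<\frac12$. For any blow-down, \eqref{eq-mass} and \eqref{eq-P} give
\[
\mu_{\hat v}(\hat S_M)\le CM^{m-q+\frac12}=o(M).
\]
Let $e$ span $Z$, let $\tilde v$ be an invariant approximation of $\hat v$ in $\hat S_M$, and put $\psi=\log\tilde v_{ee}$. Write $|\nabla\psi|^2=\tilde v^{ab}\psi_a\psi_b$. At a given point choose affine coordinates in which $D^2\tilde v=I$ and $e$ is parallel to $e_1$. Since $\sum_a\tilde v_{1aa}=0$,
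\[
L_{\tilde v}\psi=\sum_{a>1}\tilde v_{11a}^2+\sum_{a,b>1}\tilde v_{1ab}^2\ge\frac{|\nabla\psi|^2}{n-1}.
\]
Let $\chi=M^{-1}(\ell_M-M/2-\tilde v)_+$. Integration by parts gives
\[
\int\chi^2|\nabla\psi|^2d\mu_{\tilde v}\le C\int|\nabla\chi|^2d\mu_{\tilde v}=\frac{Cn}M\int\chi\,d\mu_{\tilde v}.
\]
The right side tends to $0$ as $M\to\infty$, and $\chi\to\frac12$ locally uniformly. Moreover $|\p_e(\tilde v_{ee}^{-1/2})|\le|\nabla\psi|$.

Since $Z$ lies in the support of $\mu_{\hat v}$, every segment in $Z$ is a limit of parallel segments on which the oscillation of $\tilde v_{ee}^{-1/2}$ tends to $0$. Thus $\hat v$ is quadratic on $Z$. The shortest chords of $E_{Mt_\nu}$ tend to $Z$ after rescaling, so $a_n(Mt)/a_n(t)\to\sqrt M$ as $t\to\infty$. Hence every sequence is good.
\end{proof}

The next two lemmas concern the equation which remains in the $y$-variables. The proof of the first follows the scheme of \cite[Section 2]{WZ}, where a parabolic analogue is treated.

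\begin{lemma}\label{lem-reflect}
Let $w\ge w(0)=0$ be convex on $\R^j$. Assume that $w^\circ(2y)\le Cw^\circ(y)$, and that the sets $\{w^\circ<t\}$ have bounded eccentricity for $t\ge1$. Let $P=\Int\dom w^*$, and let $\varpi>0$ be a function on $P$, some positive power of which is concave. Suppose that $0<s<j$ and
\begin{equation}\label{eq-weight}
\int_{\p w(F)}\varpi\,dx=g(F):=\int_F|y|^{-s}dy\qquad\text{for all Borel sets }F .
\end{equation}
Then $P=\R^j$, and hence $\varpi$ is constant.
\end{lemma}

\begin{proof}
Suppose that $P\ne\R^j$.

\smallskip
{\em Step 1: reduction to a cone.} Let $\rho(t)$ be the circumradius of $\{w^\circ<t\}$, and let $b(t)=t/\rho(t)$. The convex hull of $\p w(B_\rho)$ lies in $B_{Cb}$, it has width at least $cb$ in every direction, and $w^*\le Ct$ on it. So $\p w(B_{C\rho})$ contains a ball of radius $cb$. By \eqref{eq-weight} and the concavity assumption,
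\[
\int_{P\cap B_{Cb}}\varpi\approx\rho^{j-s}
\]
for any large fixed $C$. If $b(Mt)\le2b(t)$, it follows that $\rho(Mt)\le C\rho(t)$, and so $M\le C$. Thus $b$ grows at least like a power of $t$.

Consider the compact family of limits of $w(\rho(t)y)/t$ as $t\to\infty$. The rescaled weights are locally bounded, and bounded below on a ball. So each limit satisfies the assumptions of the lemma, now for all $t>0$. The growth of $b$ shows that its subdifferential at $0$ is $\{0\}$. Its domain lies in the recession cone of $\bar P$.

Choose a member of the family which minimizes $\int_Pe^{-|x|^2}dx$; this quantity is lower semicontinuous. Its own limits belong to the family, and their domains lie in the recession cone of its domain. Since $0\in\bar P$, minimality shows that its domain is a cone. So we may assume that $P$ is a cone and that $\p w(0)=\{0\}$.

\smallskip
{\em Step 2: a contact set $\mathcal C$ of $w$ with more than one point has no exposed point $y_0\neq0$.} Otherwise, write $\mathcal C=\{w=\ell\}$. Choose an affine function $a$ which attains its maximum on $\mathcal C$ only at $y_0$, has $a(y_0)=1$, and vanishes somewhere on $\mathcal C$. We can arrange that $\mathcal C\cap\{a\ge0\}$ is a small neighborhood of $y_0$ in $\mathcal C$. As $\delta\to0$, the sets $S=\{w-\ell<\delta a\}$ converge to this neighborhood.

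Normalize $S$ by an affine map, and consider $\phi=(w-\ell)/\delta-a$ in the new coordinates. Then $-2\le\phi\le0$ in $S$, $\phi(y_0)=-1$, and $d:=\dist(y_0,\p S)\to0$. The set $\p\phi(S)$ contains a convex set of volume $c/d$ which contains $B_c$. If $S'$ is $S$ contracted by $\frac12$ about its barycenter, then $\p\phi(S')\subset B_C$. By concavity, the transformed weight has integral at least $c\varpi(0)/d$ over $\p\phi(S)$, and at most $C\varpi(0)$ over $\p\phi(S')$. This contradicts $g(S)\le Cg(S')$.

\smallskip
{\em Step 3: reflection.} Let $L$ be the largest subspace contained in $\bar P$. A pointed cone meets the interior of its dual cone. So there is a unit vector $e\in P\cap L^\perp$ with $x\cdot e>0$ on $\bar P\setminus L$.

Contact sets contain no lines. If $x\in L\setminus\{0\}$, then $\p w^*(x)$ does not contain $0$, and it is unbounded unless it is empty. By Step 2 it is empty. Likewise, $\{w=0\}$ is a cone with vertex $0$, and its nonzero points satisfy $y\cdot e<0$. Thus
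\begin{equation}\label{eq-face}
y\ne0,\quad\p w(y)\cap L\ne\emptyset\qquad\Longrightarrow\qquad w(y)=0,\quad y\cdot e<0 .
\end{equation}

Let $\bar y$ be the reflection of $y$ in $e^\perp$. For $\lambda>0$ let $x^\lambda$ be the reflection of $x$ in $\{x\cdot e=\lambda\}$. Put
\[
w_1(y)=\sup_{x\cdot e\le\lambda}\big(x\cdot y-w^*(x)\big),\qquad w_2(y)=\sup_{x\cdot e\le\lambda}\big(x\cdot y-w^*(x^\lambda)\big).
\]
The open set $G=\{w_1>w_2\}$ contains $0$. For $y\in G$ the first supremum is not attained on the reflecting plane. So on $G$ we have $w_1=w$ and $\p w\subset\{x\cdot e<\lambda\}$.

As $\lambda\to0$, $w_2(y)\to w(\bar y)$ locally uniformly. If $G$ met the unit sphere for a sequence $\lambda\to0$, a limit point $y$ would satisfy $\p w(y)\cap L\neq\emptyset$ and $w(\bar y)\le w(y)$. Then \eqref{eq-face} would apply to both $y$ and $\bar y$, which is impossible. We fix $\lambda$ such that $G\cap\p B_1=\emptyset$.

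For small $\tau>0$ and $\kappa<1$ close to $1$, the set
\[
G'=\{y\in B_1:\ w_1(y)>\kappa^{-1}w_2(\kappa y)+\tau\}
\]
is non-empty and compactly contained in $G\cap B_1$. So $\p w(G')\subset\p w_2(\kappa G')$. By concavity $\varpi$ is nondecreasing along $e$, so $\varpi(x)\le\varpi(x^\lambda)$ when $x\cdot e\le\lambda$. Since $g$ is invariant under reflection,
\[
g(G')\le\int_{\p w_2(\kappa G')}\varpi(x^\lambda)\,dx\le g(\kappa G')=\kappa^{j-s}g(G').
\]
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem-radial}
Let $w$ be as in Lemma \ref{lem-reflect}, with bounded eccentricity for all $t>0$, and let $\sigma=2-s/j$. Then $r^{-\sigma}w(ry)$ converges to a positive multiple of $|y|^\sigma$ along some sequence $r\to0$.
\end{lemma}

\begin{proof}
We have $\det D^2w=c|y|^{-s}$, so $w^\circ\approx|y|^\sigma$ by Lemma \ref{lem-sec}. Lemma \ref{lem-reflect} applies to every limit of the functions $r^{-\sigma}w(ry)$. So the contact sets of such a limit are compact, and by Caffarelli's theorem they are points. By compactness, $w\approx|y|^\sigma$, and the rescalings are precompact in $C^2_{loc}(\R^j\setminus\{0\})$.

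We now use the monotonicity formula of \cite{CT}, in the following form. Let $\psi=y\cdot Dw\approx|y|^\sigma$ and
\[
I(t)=\int e^{-\psi/t}d\mu_w\approx t^{d_0},\qquad d_0=\frac{j-s}\sigma .
\]
Let $\langle\cdot\rangle$ be the mean for the measure $e^{-\psi/t}\mu_w$, and put $d=tI'/I=\langle\psi\rangle/t$. With respect to $\mu_w$, the vector fields $y$ and $(D^2w)^{-1}Dw$ have divergence $j-s$ and $j$. Integrating by parts, with no contribution from the origin, we get
\[
\langle w_{ab}y^ay^b\rangle=t(j-s-d),\qquad\langle w^{ab}w_aw_b\rangle=t(j-d).
\]
Put $N=D^2w\,y-(\sigma-1)Dw$. Since $j-s=j(\sigma-1)$, it follows that
\[
\langle w^{ab}N_aN_b\rangle=t\sigma^2(d_0-d).
\]
So $d\le d_0$, and $\int_0^1(d_0-d)\,dt/t<\infty$. Hence some limit as $r\to0$ has $N=0$, and it is homogeneous of degree $\sigma$.

If $j=1$, the limit is even by the equation. If $j\ge2$, write it as $h^\sigma$. Then $h$ is the support function of a smooth closed strictly convex hypersurface in $\R^j$, and the equation reads $K^{1/(j+1-s)}=ch$. For exponents greater than $\frac1{j+1}$, the only such hypersurfaces are spheres about the origin, by \cite{An03} for $j=2$ and by \cite{BCD} for $j\ge3$.
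\end{proof}

From now on we assume that a good sequence exists. We let $l$ be the largest number which occurs in the type of a good sequence.

Let $\hat v$ be a blow-down along a good sequence $\tau_\nu$ of this type, and let $M_p\to\infty$. If $\nu(p)\to\infty$ fast enough, then $\tau_{\nu(p)}+\log M_p$ is good by \eqref{eq-Y}, and $a_l/a_m\to\infty$ along it. So it has the same type. A blow-down $\check v$ along it is a limit of functions $c_p\,\hat v\circ T_p/M_p$, where $c_p\approx1$ and the linear maps $T_p$ satisfy $T_pB_1\approx\hat E_{M_p}$. We call $\check v$ a {\em second blow-down}.

\begin{lemma}\label{lem-split}
Every second blow-down has the form
\[
\check v=h_\Omega(\eta)+w(y+\mathsf B_1\eta)+Q(z+\mathsf B_2\eta+\mathsf B_3y).
\]
Here $\Omega$ is a bounded convex domain, $Q$ is positive definite, the $\mathsf B_i$ are linear, and $w$ satisfies the assumptions of Lemma \ref{lem-radial}.
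\end{lemma}

\begin{proof}
Since $\tau_\nu$ is good, $\hat E_M\cap Z$ has $k$-dimensional volume at least $cM^{k/2}$ for $M\ge1$. By Lemma \ref{lem-pog}, it is comparable to a ball of radius $\sqrt M$, and
\[
\mathcal N(e):=\sup_{\xi\in\R^n,\ h>0}h^{-2}\delta_{he}^2\hat v(\xi)\le C|e|^2\qquad\text{for }e\in Z .
\]
The square root of $\mathcal N$ is a seminorm, so $\mathcal N$ is continuous.

The subspaces $T_p^{-1}Z$ converge to $Z$, because \eqref{eq-limit} has no other translation symmetries. Fix $e\in Z$, and choose $e_p\in T_p^{-1}Z$ converging to $e$. The numbers $\mathcal N_p=c_p\mathcal N(T_pe_p)/M_p$ are bounded. We may assume that they converge to $\mathcal N_\infty$, and that the directions of $T_pe_p$ converge.

Choose points and steps which nearly attain the supremum for the limiting direction, and let them vary slowly with $p$. After rescaling we obtain $\xi_p\to0$ and $h_p\to0$. Let $v_p$ be sufficiently close invariant approximations of $c_p\hat v\circ T_p/M_p$, on domains exhausting $\R^n$. Then
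\[
\psi_p=\mathcal N_p+\tfrac1p-h_p^{-2}\delta^2_{h_pe_p}v_p
\]
is nonnegative and bounded, and $\psi_p(\xi_p)\to0$. By \eqref{eq-conc}, $L_{v_p}\psi_p\le0$. Lemma \ref{lem-prop} shows that $\int_{B_R}\psi_p\,d\mu_{v_p}\to0$ for all $R$.

Translations along $e_p$ preserve $\mu_{v_p}$. Averaging over them with the weight $(1-|\theta|)_+$, we conclude that $\delta_e^2\check v\equiv\mathcal N_\infty$ on $H$. This holds for every $e\in Z$, so $\check v(0,y,z)=w_0(y)+b(y)\cdot z+Q(z)$. Convexity forces $b$ to be affine, and $b(0)=0$ because $\check v\ge0$. The form $Q$ is positive definite because the sections are bounded. Thus
\[
\check v(0,y,z)=w(y)+Q(z+\mathsf B_3y).
\]

Let $\check\cD=\Int\dom\check v^*$. By \eqref{eq-limit}, $\check v^*$ does not depend on $x'$ in $\check\cD$. So it coincides there with the Legendre transform of $\check v(0,\cdot)$. The fibers of $\check\cD$ over the $x''$-space are bounded, since $\check v$ is finite. By the Brunn--Minkowski inequality, their volume $\varpi$ has a concave $l$-th root (if $l=0$, then $\varpi=1$). After the shear $z\mapsto z+\mathsf B_3y$, the domain of $\varpi$ is $\Int\dom w^*\times\R^k$. So $\varpi$ does not depend on the last $k$ variables, and a multiple of it satisfies \eqref{eq-weight}.

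By the maximality of $l$, $\limsup_\nu(X_{l+1}-X_m)(\tau_\nu+T)$ is bounded independently of $T\ge0$. Together with Lemma \ref{lem-k}, this shows that the sets $\{w^\circ<t\}$ have bounded eccentricity for all $t>0$. By Lemma \ref{lem-reflect}, $\check\cD$ projects onto the whole $x''$-space. A convex set with this property and with bounded fibers is an oblique cylinder $\{x'-\mathsf Bx''\in\Omega\}$. Taking the Legendre transform finishes the proof.
\end{proof}

\begin{prop}\label{prop-conv}
Suppose that a good sequence exists. Then there are a model $V_*$ of type $(l,j,k)$ and adapted maps $A_i$ with $\e(A_i)\to0$, such that $v_{A_i}\to V_*$ locally uniformly. Moreover,
\begin{equation}\label{eq-gaps}
\frac1{a_m}+\frac{a_m}{a_l}+\frac{a_{n-k+1}}{a_m}\to0\qquad\text{as }t\to\infty ,
\end{equation}
where the second term is omitted if $l=0$ and the third if $k=0$.
\end{prop}

\begin{proof}
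By Lemmas \ref{lem-radial} and \ref{lem-split}, $r^{-1}\check v\circ\Theta_r$ converges to a model along a sequence $r\to0$. The terms $\mathsf B_i$ disappear in this limit because $1>\frac1\sigma>\frac12$. A diagonal argument gives the maps $A_i$. In view of Lemma \ref{lem-k}, it remains to show that $G:=X_l-X_m\to\infty$ when $l\ge1$.

\smallskip

Let $\tau_\nu$ be a good sequence with $G(\tau_\nu)\to\infty$. Along a subsequence, let
\[
\hat X_i(T)=\lim\big(X_i(\tau_\nu+T)-X_i(\tau_\nu)\big).
\]
For a second blow-down, the projection of $\{\check v^\circ<M\}$ to the $\eta$-space is $\{h_\Omega(\eta)+h_\Omega(-\eta)<M\}$, which grows linearly in $M$. So for $i\le l$ and every $T'$,
\[
\liminf_{T\to\infty}\big(\hat X_i(T+T')-\hat X_i(T)\big)\ge T'-C(n).
\]
Thus $\hat X_i(T)=T+o(T)$ for $i\le l$. The middle $j$ functions differ by bounded amounts, and the last $k$ add up to $kT/2+O(1)$. By \eqref{eq-vol}, $\hat X_m(T)=T/\sigma+o(T)$. In particular $\hat X_l-\hat X_m\to\infty$.

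Arguing by contradiction, we obtain $\delta,G_0,T_0>0$ with the following property. If $\tau$ is large, $G(\tau)\ge G_0$, and
\begin{equation}\label{eq-star}
Y(\tau+T)\ge Y(\tau)-C_0-\delta T\qquad\text{for all }T\ge0,
\end{equation}
then $G(\tau+T)\ge G(\tau)+1$ for some $T\le T_0$.

\smallskip

We start at $\tau_\nu$, with $\nu$ large, and move forward in steps as long as $G\ge G_0$. If \eqref{eq-star} holds, we take the step just described. Otherwise we take a step $T$ for which \eqref{eq-star} fails. Since $G$ and $Y$ are Lipschitz, the lengths of the steps are bounded below.

Suppose that we have advanced by $T$, and that the steps of the second kind have total length $T'$. Apply \eqref{eq-Y} to each maximal run of steps of the first kind. All but one of the constants $C_0$ are cancelled by steps of the second kind, so
\[
-C_1-\delta_\nu T\le Y(\tau_\nu+T)-Y(\tau_\nu)\le C_0+\e T-\delta T' .
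\]
For small $\e$ and large $\nu$, this gives
\[
G(\tau_\nu+T)-G(\tau_\nu)\ge\frac{T-T'}{T_0}-T'\ge\frac T{2T_0}-C,
\]
with $C$ independent of $\nu$. So the procedure never stops, and $G\to\infty$.
\end{proof}

\section{Stability of model solutions}\label{sec-stab}

In this section we show that a solution which is close to a model stays close to it at smaller scales, for as long as $\e(A)$ is small. We begin with the linearized equation. Let $W=\gamma|y|^\sigma+Q(z)$. A continuous function $\phi$ on an open subset of $H$ is a {\em Jacobi field} if
\[
\int\phi\,(\cof D^2W)^{ab}\chi_{ab}\,d\zeta=0\qquad\text{for all }\chi\in C_c^\infty .
\]

\begin{lemma}\label{lem-linear}
If $\phi$ is a Jacobi field in $B_1\subset H$ with $|\phi|\le1$, then
\[
\big|\phi-\ell(\zeta)-\gamma'|y|^\sigma-Q'(z)\big|\le CW^{1+\delta}\qquad\text{in }B_{1/2}.
\]
Here $\delta>0$, $\ell$ is affine, $Q'$ is a quadratic form, all coefficients are bounded by $C$, and $L_W(\gamma'|y|^\sigma+Q')=0$. The constant $C$ is locally uniform in $W$. Consequently, a Jacobi field on $H$ with $|\phi|\le C(1+W)^\theta$, $\theta<1$, is affine.
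\end{lemma}

\begin{proof}
We may assume that $W=r^\sigma/\sigma+|z|^2/2$, where $r=|y|$. Then
\[
L_W=\cL+\Delta_z,\qquad\cL=r^{2-\sigma}\Big(\frac{\p_r^2}{\sigma-1}+\frac{j-1}r\p_r+\frac{\Delta_{S^{j-1}}}{r^2}\Big).
\]
Jacobi fields are smooth solutions of $L_W\phi=0$ where $r>0$.

\smallskip
{\em Derivatives in $z$.} Let $\varrho=4(\sigma-1)\sigma^{-2}r^\sigma+|z-z_0|^2$. Then $L_WF(\varrho)=4\varrho F''+cF'$ for a constant $c>0$. We may use $F(\varrho)$ as a test function, as one sees by replacing $r^2$ with $r^2+\e$. It follows that a weighted mean of $\phi$ over each small level set of $\varrho$ equals $\phi(0,z_0)$. Hence Jacobi fields satisfy the maximum principle.

Now we use Brandt's reflection argument. Fix $\zeta_0=(y_0,z_0)$ and a small $\rho>0$. Let $d$ be a coordinate of $z-z_0$, and let $\ell_0$ be the tangent plane of $W$ at $\zeta_0$. On $B_\rho(\zeta_0)\cap\{d>0\}$, compare the odd part of $\phi$ in $d$ with a multiple of the Jacobi field
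\[
W-\ell_0+\tfrac{j+k}2\,d(\rho-d).
\]
This gives an interior Lipschitz bound in $z$. Repeating it for difference quotients, we find that all $z$-derivatives of $\phi$ are locally bounded. By interpolation they are continuous, so they are Jacobi fields.

\smallskip
{\em Expansion in $y$.} Fix $z$. Then $\cL\phi=F:=-\Delta_z\phi$. We claim that if $F=O(r^\kappa)$, with $\kappa\ge0$ small, then
\begin{equation}\label{eq-exp}
\phi=a+b\cdot y+O(r^{\sigma+\kappa}).
\end{equation}
We decompose $\phi$ into spherical harmonics. In degrees $0$ and $1$ the resulting ODE has a particular solution of size $O(r^{\sigma+\kappa})$, because $\sigma>1$. In degree $0$, the non-constant homogeneous solution has nonzero flux through $\{r=0\}$, and the weak equation excludes it. In degree $1$ the homogeneous solutions are $r$ and $r^{-(j-1)(\sigma-1)}$, and continuity excludes the second.

The $L^2(S^{j-1})$-norm $N(r)$ of the remaining part satisfies $N(0)=0$ and
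\[
\frac{N''}{\sigma-1}+\frac{j-1}rN'-\frac{2j}{r^2}N\ge-Cr^{\sigma+\kappa-2}
\]
where it is positive. Since $j\sigma<2j$, a large multiple of $r^{\sigma+\kappa}$ is a supersolution. This proves \eqref{eq-exp} in $L^2(S^{j-1})$. Elliptic estimates on annuli make it pointwise.

With $\kappa=0$, \eqref{eq-exp} shows that every $z$-derivative of $\phi$ differs by $O(r)$ from its value at $y=0$. So $F=F|_{y=0}+O(r)$, and we may apply \eqref{eq-exp} with $\kappa>0$ to $\phi-F|_{y=0}\,r^\sigma/(j\sigma)$. Also
\[
\phi(y,z)=\phi(y,0)+\phi(0,z)-\phi(0,0)+O(r|z|).
\]
Since $\frac1\sigma+\frac12>1$, Taylor's formula for $\phi(0,z)$ gives the stated expansion. For the last assertion, apply it to $M^{-\theta}\phi\circ\Theta_M$ and let $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $O$ be a ball about $0$ or the whole space, and let $V=h_\Omega+W$. Let $v_i$ and $\tilde v_i$ be smooth strictly convex functions, on domains exhausting $O$, which converge locally uniformly to $V$ and satisfy $\det D^2v_i=\det D^2\tilde v_i$. Suppose that $\phi_i=(v_i-\tilde v_i)/N_i$ is locally uniformly bounded, where $N_i>0$. Then, along a subsequence, there is a continuous function $\phi$ on $O\cap H$ such that
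\[
\phi_i(\xi_i)\to\phi(\xi)\qquad\text{whenever }\xi_i\to\xi\in O\cap H .
\]
The limit is a Jacobi field if $l=0$. The same holds if $O=\R^n$ and, for some $\theta<1$, $|\phi_i|\le CM^\theta$ on $\Theta_MB_1$ for all $M\ge1$.
\end{lemma}

\begin{proof}
Fix $\xi_0\in O\cap H$. Any subsequence has a further subsequence for which the limits
\[
\phi^+=\lim_{\rho\to0}\lim_{i\to\infty}\sup_{B_\rho(\xi_0)}\phi_i,\qquad\phi^-=\lim_{\rho\to0}\lim_{i\to\infty}\inf_{B_\rho(\xi_0)}\phi_i
\]
exist, with $\rho$ rational. By the Arzel\`a--Ascoli argument, it suffices to prove that $\phi^+=\phi^-$.

We blow up at $\xi_0$ and subtract the tangent plane of $W$. If $y_0=0$ we use $\Theta_r$, and $V$ is unchanged. If $y_0\ne0$ we use $(r\eta,\sqrt r\zeta)$, and $V$ converges to $h_\Omega$ plus a positive definite quadratic form in $\zeta$. Let $r=r_i\to0$ slowly. Then the rescaled $v_i$ and $\tilde v_i$ converge to this limit. Moreover $\phi^--o(1)\le\phi_i\le\phi^++o(1)$ on domains exhausting $\R^n$, and both bounds are nearly attained in the unit ball.

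By \eqref{eq-conc}, $L_{v_i}\phi_i\le0\le L_{\tilde v_i}\phi_i$. Lemma \ref{lem-prop} shows that $\phi_i$ tends in measure to both $\phi^-$ and $\phi^+$, with respect to the same measures. So $\phi^-=\phi^+$.

If $l=0$, we pass to the limit in \eqref{eq-cof}. In the other case we use the test function $\chi(\zeta)\chi_0(\eta/M)$, where $\chi_0=1$ near $0$. The matrices $\mathcal U$ converge to $\cof D^2V$, whose diagonal blocks are
\[
\cof D^2h_\Omega\otimes\mu_W\qquad\text{and}\qquad|\Omega|\,\delta_0\otimes\cof D^2W .
\]
The second block gives the integral in the definition of a Jacobi field. The mixed terms are supported away from $H$, so they tend to $0$ by the Cauchy--Schwarz inequality. By homogeneity, $\cof D^2h_\Omega$ has mass $CM$ in the ball of radius $M$. So the first block contributes at most $CM^{\theta-1}$, and we let $M\to\infty$.
\end{proof}

Fix a model $V_*$. In the next lemma $v$ is a convex solution of $\det D^2v=f_A$ in $B_R$, $w=v(0,\cdot)$, and $V=h_\Omega+W$ is a model near $V_*$. We put
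\[
\vartheta=\|v-w-h_\Omega\|_{L^\infty(B_2)},\qquad\mathcal E=\|w-W\|_{L^\infty(B_2\cap H)},\qquad\omega=\e(A)+R^{-1}.
\]

\begin{lemma}\label{lem-step}
There are $r\in(0,1)$ and $c,C>0$, depending only on $V_*$, with the following property. If $\vartheta+\mathcal E+\omega$ is small enough, then there are a model $V'$ and an affine function $\ell(\zeta)$ such that the corresponding quantities for $r^{-1}v\circ\Theta_r-\ell$ and $V'$ satisfy
\[
\vartheta'\le\tfrac12\vartheta+C\omega^c,\qquad\mathcal E'\le\tfrac12\mathcal E+C(\vartheta+\omega)^c .
\]
Moreover $\|V'-V\|_{L^\infty(B_2)}\le C\mathcal E+C(\vartheta+\omega)^c$.
\end{lemma}

\begin{proof}
{\em Step 1: the cross-section.} This step is void if $l=0$. Let $u$ and $U$ be the Legendre transforms of $v$ and $w$ over $B_R$, so that $U(x'')=\min_{x'}u(x',x'')$. The convex set $\mathcal K=\{u\le1\}$ is uniformly bounded. Let $h(x'',\cdot)$ be the support function of its fiber over $x''$. We only consider $|x''|\le2c_0$, where $c_0$ is small.

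Suppose that $x'\in\Omega$ and $\dist(x',\p\Omega)>\vartheta$. Then the minimum of $v-x\cdot\xi$ over $\{|\eta|\le1,\ |\zeta|\le1\}$ is attained in the interior, and $u(x)\le U(x'')+\vartheta\le1$. So $\mathcal K$ contains balls of a fixed radius centered over these $x''$, and
\[
h(x'',\eta)\ge h_\Omega(\eta)-C\vartheta|\eta| .
\]

Let $\theta=\omega^c$, and let $\mathcal K_\theta$ be the set of points of $\mathcal K$ at distance at least $\theta$ from $\p\mathcal K$. There $|Du|\le C/\theta<R$. If $c$ is small, then \eqref{eq-dens} gives
\[
\int_{\mathcal K_\theta}|D_{x'}u|\,dx\le\int_{B_{C/\theta}}|\eta|f_A\,d\xi\le\theta^{2n+1}.
\]
Averaging over balls of radius $\theta^2$, we see that $u$ oscillates by at most $C\theta$ on each fiber of $\mathcal K_{2\theta}$. These fibers contain balls of a fixed radius, so convexity gives
\begin{equation}\label{eq-flat}
u\le U+C\theta\qquad\text{on }\mathcal K_{2\theta}\cap\{|x''|\le2c_0\}.
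\end{equation}
They also lie within $C\theta$ of the fibers of $\mathcal K$. If $x''\in\p w(\zeta)$ and $|\eta|\le1$, it follows from \eqref{eq-flat} that
\begin{equation}\label{eq-lower}
v(\eta,\zeta)\ge w(\zeta)+h(x'',\eta)-C\theta .
\end{equation}
In particular $|h(x'',\eta)-h_\Omega(\eta)|\le C(\vartheta+\theta)$ for $|\eta|=1$. Since $h$ is concave in $x''$, its Lipschitz constant in $x''$ on $B_{c_0}$ is at most $C(\vartheta+\theta)|\eta|$.

Let $\Omega'$ be the interior of the fiber over $0$. Let $\xi\in\Theta_rB_2$, and assume that $\vartheta+\mathcal E$ is small depending on $r$. Every $x\in\p v(\xi)$ lies in $\mathcal K$ and has $|x''|\le Cr^\beta$, and the same bound holds on $\p w(\zeta)$. By convexity, $v(\xi)-w(\zeta)\le x'\cdot\eta\le h(x'',\eta)$. Together with \eqref{eq-lower}, this gives
\[
|v-w-h_{\Omega'}|\le Cr^{1+\beta}\vartheta+C\theta\qquad\text{on }\Theta_rB_2 .
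\]
For small $r$ this is the bound for $\vartheta'$.

\smallskip
{\em Step 2: the equation on $H$.} We now work in the unit ball $B$ of $H$. We apply \eqref{eq-cof} to $v$ and $h_\Omega+w$, and use \eqref{eq-dens}. This gives
\begin{equation}\label{eq-weak}
\Big|\int\chi\,\big(|\Omega|\,d\mu_w-g_A\,d\zeta\big)\Big|\le C(\vartheta+\omega)^c\|\chi\|_{C^2}\qquad\text{for }\chi\in C^2_c(B).
\end{equation}
The function $W$ satisfies the same estimate. Let $\tilde w$ and $\tilde W$ be the convex functions in $B$ with Monge--Amp\`ere density $g_A/|\Omega|$ and with boundary values $w$ and $W$. We claim that, for a smaller $c$,
\begin{equation}\label{eq-approx}
\|w-\tilde w\|_\infty+\|W-\tilde W\|_\infty\le C(\vartheta+\omega)^c .
\end{equation}

Convexity and Alexandrov's estimate give $|w-\tilde w|\le C\dist(\cdot,\p B)^c$. Suppose that $M=\sup(w-\tilde w)>0$, and let
\[
\chi=\big(w+\tfrac M4|\zeta|^2-\tilde w-\tfrac M2\big)_+ .
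\]
This function vanishes within distance $cM^C$ of $\p B$. Its Lipschitz constant is at most $CM^{-C}$, and its maximum is at least $M/2$. The comparison principle on its superlevel sets yields
\[
\int\chi\,d(\mu_{\tilde w}-\mu_w)\ge(M/2)^{j+k}\int\chi\,d\zeta\ge cM^C .
\]
Mollifying $\chi$ and using \eqref{eq-weak}, we bound $M$ by a power of $\vartheta+\omega$. The other three bounds in \eqref{eq-approx} are proved in the same way.

\smallskip
{\em Step 3: improvement.} By comparison, $|\tilde w-\tilde W|\le\mathcal E$, and we may assume that $\mathcal E>0$. As $\vartheta+\mathcal E+\omega\to0$, both functions approach the strictly convex function $W$. So a contact set through a given compact subset of $B$ cannot reach $\p B$. By Caffarelli's theorems, both functions are smooth and strictly convex there.

We apply Lemma \ref{lem-compact} in $H$. If $\vartheta+\mathcal E+\omega$ is small depending on $r$, then $(\tilde w-\tilde W)/\mathcal E$ is within $r^2$ of a Jacobi field bounded by $1$, on $B_{1/2}$. With $\ell,\gamma',Q'$ from Lemma \ref{lem-linear}, we get
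\[
\big|w-W-\mathcal E(\ell+\gamma'|y|^\sigma+Q')\big|\le C(r^{1+\delta}+r^2)\mathcal E+C(\vartheta+\omega)^c\qquad\text{on }\Theta_rB_2\cap H .
\]
Let $V'$ be the model of $(\Omega',Q+\mathcal EQ')$. Since $L_W(\gamma'|y|^\sigma+Q')=0$, its coefficient of $|y|^\sigma$ is $\gamma+\mathcal E\gamma'+O(\mathcal E^2+\vartheta+\theta)$. Choosing $r$ small completes the proof.
\end{proof}

\begin{prop}\label{prop-stab}
For each model $V_*$ there are $r\in(0,1)$ and $\e_0,c,C>0$ with the following property. Let $v$ solve $\det D^2v=f_A$ in $B_R$, and suppose that
\[
\kappa:=\|v-V_*\|_{L^\infty(B_2)}+R^{-1}\le\e_0 .
\]
Then for every integer $i\ge0$ with $\e_i':=\e(A\Theta_{r^i})\le\e_0$ there is an affine function $\ell_i(\zeta)$ such that
\[
\|r^{-i}v\circ\Theta_{r^i}-V_*-\ell_i\|_{L^\infty(B_2)}\le C(\kappa+\e'_i)^c .
\]
\end{prop}

\begin{proof}
We iterate Lemma \ref{lem-step}. By \eqref{eq-eps}, at step $p\le i$ we have
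\[
\omega\le r^{\beta(i-p)}\e'_i+r^{p/2}\kappa .
\]
So the sums over $p\le i$ of $\omega^c$, $\vartheta^c$ and $\mathcal E$ are all bounded by a power of $\kappa+\e'_i$. The same is true of the total change of the model. If $\e_0$ is small, the hypotheses of the lemma therefore hold at each step.
\end{proof}

\section{Existence of translating solitons}\label{sec-existence}\label{sec-exist}

\begin{lemma}\label{lem-rate}
Let $v$ solve \eqref{eq-v}, let $V$ be the model of $(\Omega,Q)$, and let $r\in(0,1)$. Suppose that for all large $t\in r^{\mathbb Z}$ there is an affine function $\ell_t(\zeta)$ such that
\begin{equation}\label{eq-rate}
\|t^{-1}v\circ\Theta_t-V-\ell_t\|_{L^\infty(B_1)}\le Ct^{-\delta}.
\end{equation}
Then the conclusions of Theorem \ref{thm-exist} hold for $v$.
\end{lemma}

\begin{proof}
We may assume that $\delta<\beta$. Comparing two consecutive scales gives $\|\ell_{t/r}-r\,\ell_t\circ\Theta_{1/r}\|\le Ct^{-\delta}$. The rescaling multiplies the coefficients of an affine function of $\zeta$ by at most $r^\beta$. So $\ell_t=O(t^{-\delta})$, and \eqref{eq-asymp} follows. The formula for $Q$ is then immediate.

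If $x'\in\Omega$, then $v-x\cdot\xi$ is coercive by \eqref{eq-asymp}, so $x\in\cD$. If $x\in\cD$, then $tx'\cdot\eta\le v(t\eta,0)+u(x)$ for all $t$ and $\eta$, so $x'\in\bar\Omega$. Since $\cD$ is open, $\cD=\Omega\times\R^{n-l}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
Let $r$ be given by Proposition \ref{prop-stab} for $V_*=V$, and let $t_i=r^{-i}$. Let $\bar v_i$ solve
\[
\det D^2\bar v_i=f_{\Theta_{t_i}}\quad\text{in }B_{R_i},\qquad\bar v_i=V\quad\text{on }\p B_{R_i}.
\]
The right sides converge weakly to $\mu_V$. If $R_i\to\infty$ slowly enough, the stability of the Dirichlet problem gives $\bar v_i\to V$ locally uniformly.

The functions $v_i=t_i\,\bar v_i\circ\Theta_{t_i}^{-1}$ solve \eqref{eq-v} on domains exhausting $\R^n$. Since $\e(\Theta_t)\le3t^{-\beta}$, Proposition \ref{prop-stab} gives
\[
\|t^{-1}v_i\circ\Theta_t-V-\ell_{i,t}\|_{L^\infty(B_2)}\le C(\kappa_i+t^{-\beta})^c,\qquad\kappa_i\to0,
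\]
for all $t\in r^{\mathbb Z}$ with $C\le t\le t_i$. After we subtract affine functions of $\zeta$, the $v_i$ are locally uniformly bounded. A subsequence converges to an entire solution of \eqref{eq-v} which satisfies \eqref{eq-rate}. The theorem follows from Lemma \ref{lem-rate} and Proposition \ref{prop-legendre}.
\end{proof}

\section{Uniqueness of translating solitons}\label{sec-unique}

We first explain the idea. The difference of two solutions with the same model grows more slowly than the model. After normalization it converges on $H$ to a Jacobi field, which must be affine. The limit measure vanishes off $H$, so this says nothing about the directions $\eta$. There we use a barrier, which comes from the failure of \eqref{eq-v} to be invariant under $\Theta_t$.

\begin{prop}\label{prop-unique}
If two solutions $v$ and $\tilde v$ of \eqref{eq-v} satisfy \eqref{eq-asymp} with the same model $V$, then $v-\tilde v$ is an affine function of $\zeta$.
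\end{prop}

\begin{proof}
After a translation we have $0\in\Omega$, so that $V>0$ away from $0$. Let
\[
N(t)=\inf_\ell\|v-\tilde v-\ell\|_{L^\infty(\Theta_tB_1)},
\]
where $\ell$ runs over the affine functions of $\zeta$. Suppose that $N\not\equiv0$. Fix $\theta$ with $\max\{1-\delta,\frac1\sigma\}<\theta<1$. Since $t^{-\theta}N(t)\to0$, we can choose $t_i$ which maximizes $t^{-\theta}N(t)$ on $[i,\infty)$. Let $\ell_i$ be optimal at $t_i$, and put
\[
v_i=t_i^{-1}v\circ\Theta_{t_i},\qquad\tilde v_i=t_i^{-1}(\tilde v+\ell_i)\circ\Theta_{t_i},\qquad\phi_i=\frac{t_i}{N(t_i)}(v_i-\tilde v_i).
\]
Both $v_i$ and $\tilde v_i$ converge to $V$.

We have $N(Mt_i)\le M^\theta N(t_i)$ for $M\ge1$. Summing the changes of the optimal affine function over dyadic scales, and using $\theta>1/\sigma$, we get $|\phi_i|\le CM^\theta$ on $\Theta_MB_1$. By Lemmas \ref{lem-compact} and \ref{lem-linear}, a subsequence of $\phi_i$ converges at the points of $H$ to an affine function $\ell(\zeta)$. We claim that $\phi_i\to\ell$ uniformly on $B_1$. This will contradict the definition of $N(t_i)$.

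\smallskip

The claim is clear if $l=0$. Otherwise, let
\[
\mathcal Z=\eta\cdot\p_\eta+\tfrac1\sigma\,y\cdot\p_y+\tfrac12\,z\cdot\p_z,\qquad J_i=\mathcal Zv_i-v_i .
\]
The identity $\mathcal ZV=V$ holds for every subgradient of $V$. So $J_i\to0$ locally uniformly. On compact subsets of $\{\eta\ne0\}$ we have $\mathcal Z\log f_{\Theta_{t_i}}\to-q$, and therefore
\[
L_{v_i}J_i=2l+\frac{2j}\sigma+k-n+\mathcal Z\log f_{\Theta_{t_i}}\longrightarrow-s\Big(1-\frac1\sigma\Big)<0 .
\]
Since $L_{v_i}v_i=n$, for a large fixed $b$ the function $\Phi_i=v_i+bJ_i$ satisfies $L_{v_i}\Phi_i<0$ on these sets for large $i$. It converges locally uniformly to $V$.

Fix $M$ large and $\e>0$. Choose $\rho>0$ such that $|\phi_i-\ell|\le\e$ on $\{V\le M,\ |\eta|\le\rho\}$ for large $i$. On $\{V=M\}$ we have $|\phi_i-\ell|\le CM^{\theta-1}\Phi_i$. By \eqref{eq-conc}, $L_{v_i}(\ell-\phi_i)\ge0$. The maximum principle on $\{V<M,\ |\eta|>\rho\}$ gives
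\[
\ell-\phi_i\le2\e+CM^{\theta-1}\Phi_i .
\]
The same argument with $\tilde v_i$ bounds $\phi_i-\ell$. We let $i\to\infty$, then $\e\to0$ and $M\to\infty$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-unique} and \ref{thm-auto}]
Let $\Sigma$ be a translator. Assume that it lies above a paraboloid, or that $\alpha>\frac27$. After a translation, $v\ge v(0)=0$. By Lemma \ref{lem-good}, Proposition \ref{prop-conv} applies and gives $V_*$ and $A_i$.

Take $r$ and $\e_0$ from Proposition \ref{prop-stab}, and decrease $\e_0$ if necessary. Let $A_i'=A_i\Theta_{r^{p_i}}$, where $p_i$ is the largest integer with $\e(A_i')\le\e_0$. By \eqref{eq-eps}, $p_i\to\infty$ and $\e(A_i')\ge r\e_0$.

By Proposition \ref{prop-stab}, $v_{A_i'}$ is close to $V_*$ on $B_2$, up to an affine function. So $A_i'B_1$ is comparable to $E_t$ at $t=t(A_i')$, and $\e(A_i')$ is comparable to the left side of \eqref{eq-gaps} at that height. It follows from \eqref{eq-gaps} that $t(A_i')$ is bounded above. It is also bounded below, because $a_m\ge c$ at that height. Hence a subsequence of $A_i'$ converges to an adapted map $A$.

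Now apply Proposition \ref{prop-stab} to $v_{A_i}$ at the scales $A_i'\Theta_t$, and let $i\to\infty$. For all $t\in r^{\mathbb Z}$ with $t\ge1$ we obtain
\[
\|t^{-1}v_A\circ\Theta_t-V_*-\ell_t\|_{L^\infty(B_2)}\le Ct^{-c\beta}.
\]
After a rotation of $\R^n$, the map $A$ is block diagonal and acts on $y$ as a dilation. So it commutes with $\Theta_t$, and \eqref{eq-rate} holds with $V=t(A)\,V_*\circ A^{-1}$. This function is a model, since its Monge--Amp\`ere measure is the limit of $f_{\Theta_t}$.

By Lemma \ref{lem-rate}, $v$ satisfies \eqref{eq-asymp}, and the pair $(\Omega,Q)$ is determined by $v$. In particular, $\Sigma$ lies above a paraboloid. The uniqueness assertion is Proposition \ref{prop-unique}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An96} B. Andrews.
\newblock Contraction of convex hypersurfaces by their affine normal.
\newblock {\em J. Differential Geom.}, 43(2): 207--230, 1996.

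\bibitem{An99} B. Andrews.
\newblock Gauss curvature flow: the fate of the rolling stones.
\newblock {\em Invent. Math.}, 138(1): 151--161, 1999.

\bibitem{An03} B. Andrews.
\newblock Classification of limiting shapes for isotropic curve flows.
\newblock {\em J. Amer. Math. Soc.}, 16(2): 443--459, 2003.

\bibitem{AGN} B. Andrews, P. Guan, and L. Ni.
\newblock Flow by powers of the Gauss curvature.
\newblock {\em Adv. Math.}, 299: 174--201, 2016.

\bibitem{BCD} S. Brendle, K. Choi, and P. Daskalopoulos.
\newblock Asymptotic behavior of flows by powers of the Gaussian curvature.
\newblock {\em Acta Math.}, 219(1): 1--16, 2017.

\bibitem{Ca90} L. Caffarelli.
\newblock A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity.
\newblock {\em Ann. of Math.}, 131(1): 129--134, 1990.

\bibitem{Ca96} L. Caffarelli.
\newblock Boundary regularity of maps with convex potentials II.
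\newblock {\em Ann. of Math.}, 144(3): 453--496, 1996.

\bibitem{CG} L. Caffarelli and C. Guti\'errez.
\newblock Properties of the solutions of the linearized Monge--Amp\`ere equation.
\newblock {\em Amer. J. Math.}, 119(2): 423--465, 1997.

\bibitem{CL} L. Caffarelli and Y.Y. Li.
\newblock A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 21(1): 97--120, 2004.

\bibitem{CCD} B. Choi, K. Choi, and P. Daskalopoulos.
\newblock Uniqueness of ancient solutions to Gauss curvature flow asymptotic to a cylinder.
\newblock {\em J. Differential Geom.}, 127(1): 77--104, 2024.

\bibitem{CCK} B. Choi, K. Choi, and S. Kim.
\newblock Translating surfaces under flows by sub-affine-critical powers of Gauss curvature.
\newblock arXiv:2104.13186.

\bibitem{CCN} B. Choi, K. Choi, and D. Noh.
\newblock Ancient Gauss curvature flows of bounded width.
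\newblock arXiv:2510.05614.

\bibitem{CT} T. Collins and F. Tong.
\newblock Boundary regularity of optimal transport maps on convex domains.
\newblock arXiv:2507.05395.

\bibitem{Fig} A. Figalli.
\newblock {\em The Monge--Amp\`ere equation and its applications}.
\newblock European Mathematical Society, 2017.

\bibitem{Fi} W. Firey.
\newblock Shapes of worn stones.
\newblock {\em Mathematika}, 21(1): 1--11, 1974.

\bibitem{GN} P. Guan and L. Ni.
\newblock Entropy and a convergence theorem for Gauss curvature flow in high dimension.
\newblock {\em J. Eur. Math. Soc.}, 19(12): 3735--3761, 2017.

\bibitem{JS} Y. Jhaveri and O. Savin.
\newblock On the regularity of optimal transports between degenerate densities.
\newblock {\em Arch. Ration. Mech. Anal.}, 245: 819--861, 2022.

\bibitem{JW} H. Jian and X.-J. Wang.
\newblock Existence of entire solutions to the Monge--Amp\`ere equation.
\newblock {\em Amer. J. Math.}, 136(4): 1093--1106, 2014.

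\bibitem{JX} T. Jin and J. Xiong.
\newblock A Liouville theorem for solutions of degenerate Monge--Amp\`ere equations.
\newblock {\em Comm. Partial Differential Equations}, 39(2): 306--320, 2014.

\bibitem{LLMZ} J. Li, Y. Liu, X.-N. Ma, and D. Zhang.
\newblock Quadratic splitting for a weighted Monge--Amp\`ere equation on $(0,\infty)^l\times\R^m$.
\newblock arXiv:2611.24760.

\bibitem{Sa} O. Savin.
\newblock Small perturbation solutions for elliptic equations.
\newblock {\em Comm. Partial Differential Equations}, 32(4): 557--578, 2007.

\bibitem{Ur1} J. Urbas.
\newblock Global H\"older estimates for equations of Monge--Amp\`ere type.
\newblock {\em Invent. Math.}, 91(1): 1--29, 1988.

\bibitem{Ur2} J. Urbas.
\newblock Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers.
\newblock {\em Math. Ann.}, 311(2): 251--274, 1998.

\bibitem{WZ} X.-J. Wang and R. Zhu.
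\newblock Compact convex ancient solutions to the Gauss curvature flow.
\newblock arXiv:2612.41264.

\end{thebibliography}
\end{document}
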